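\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Sine}{\mathrm{Sine}_1}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Random matrix statistics after few switchings]{Random matrix statistics for large regular graphs after few switchings}
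\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take any sequence of regular graphs of fixed degree, with $N$ vertices and girth much larger than $\log\log N$. We show that $o(N)$ random edge switchings suffice to produce the statistics predicted by quantum chaos. With high probability, the bulk eigenvalue spacings of the switched graph follow the GOE law, and most eigenvectors have Gaussian entries of full variance, consecutive eigenvectors being independent. The number of switchings need only be large compared with $N\log\log N/\mathrm{girth}$, and no expansion is assumed. The results carry over to equilateral quantum graphs. They are deduced from a limit theorem for the Green's function at a real energy.
\end{abstract}

\maketitle

\section{Introduction}

Quantum ergodicity is the first of several predictions made for chaotic quantum systems. The finer ones are the conjecture of Bohigas, Giannoni and Schmit \cite{BGS}, that the eigenvalues are spaced like those of the Gaussian Orthogonal Ensemble (GOE), and that of Berry \cite{Be}, that the eigenfunctions have Gaussian values. Kottos and Smilansky \cite{KS} proposed quantum graphs as a testing ground for these ideas. For regular graphs, GOE spacings were observed numerically in \cite{JMRR}.

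We first recall what is known for graphs of fixed degree whose number of vertices $N$ tends to infinity.

For deterministic graphs, quantum ergodicity was proved in \cite{ALM} for regular expanders with few short cycles, and by Ingremeau, Sabri and Winn \cite{ISW} for the associated equilateral quantum graphs. More general tree-like graphs and quantum graphs were treated in \cite{AS,AISW}, and Schreier graphs in \cite{BLS}. These methods are local. They resolve energy windows of width about $1/\mathrm{girth}\ge c/\log N$, whereas the level spacing is $1/N$. In fact, girth and expansion cannot imply GOE statistics: almost all eigenvalues of the Ramanujan graphs of \cite{LPS} have multiplicity at least $cN^{1/3}$.

Much more is known for the uniformly random regular graph. Huang and Yau \cite{HY} proved a local law. Backhausz and Szegedy \cite{BS} showed that its almost eigenvectors are Gaussian, with a possibly degenerate variance. Bulk universality was recently obtained by OpenAI \cite{OA1}, also with weak disorder \cite{OA2}, and by He, Huang and Wang \cite{HHW}, who proved in addition that the variance is one. The limit is identified through Dyson Brownian motion, or through the loop equations of \cite{BH}. In these works the whole graph is random.

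These results do not say how common random matrix behaviour is near a \emph{given} graph. A natural principle is that the exceptions are unstable: a perturbation too small to affect the Benjamini--Schramm limit should restore the universal statistics. Numerical work on rewired lattices points in this direction \cite{JB}, and a result in the same spirit is known for the cutoff of the random walk \cite{HSS}.

We prove this principle for regular graphs of girth much larger than $\log\log N$. For example, starting from any regular graph of logarithmic girth, $N/\sqrt{\log N}$ random switchings produce GOE spacings and Gaussian eigenvector entries. The initial graph may be arithmetic, highly symmetric or disconnected, and all but a vanishing fraction of its edges are kept.

No local law is available for such a graph below the scale $1/\mathrm{girth}$. We therefore cut all the edges to be switched and graft infinite trees onto the loose ends. Waves leave this open graph before they can meet a cycle, so its scattering matrix can be computed at real energies. We then glue the ends, one switching at a time, and control the scattering matrix until boundedly many ends remain. A symmetry argument shows that it then follows the Circular Orthogonal Ensemble (COE), as predicted for chaotic scattering in \cite{BlS}.

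Several ideas come from earlier work. The entropy and heat flow argument in Appendix~\ref{app} adapts that of \cite{BS}. Smoothing by a damped random wave, and playing rotation invariance against switching invariance, both appear in \cite{HHW}. The Cauchy law of a resolvent at a random real energy is studied in \cite{AW} in the scalar case, and its matrix version comes from the theory of quantum dots \cite{Br}. The link between infinite Cauchy matrices and the sine process goes back to \cite{BO}.

The results are stated in Section~\ref{sec:results}. Section~\ref{sec:open} introduces open graphs. The main theorem, on the Green's function, is proved in Section~\ref{sec:main}, with one proposition deferred to Appendix~\ref{app}. Eigenvalues and eigenvectors are treated in Section~\ref{sec:eigen}.

Our statements are averaged over the energy, and they describe eigenvectors on a random edge rather than on a random ball. We also do not know whether Benjamini--Schramm convergence without a rate would suffice.

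\section{Presentation of the results}\label{sec:results}

\subsection{Background on switchings}
Fix $q\ge2$, and let $G_N$ be a $(q+1)$-regular graph on $N$ vertices. Loops and multiple edges are allowed and count as cycles. Let $\rho_{G_N}(x)$ be the largest radius of a ball around $x$ which contains no cycle.

To \emph{switch} two oriented edges $(x,y)$ and $(x',y')$ is to replace them by $\{x,x'\}$ and $\{y,y'\}$. Choose $2m$ distinct edges $e_1,\dots,e_{2m}$ of $G_N$ uniformly at random, with independent uniform orientations. Switching $e_{2i-1}$ with $e_{2i}$ for each $i\le m$ gives a $(q+1)$-regular graph $G_N^{(m)}$. We denote its adjacency matrix by $A$, its eigenvalues by $E_1\le\dots\le E_N$, and any real orthonormal eigenbasis by $(\psi_j)$.

\subsection{The limiting objects}
Fix a compact interval $I\subset(-2\sqrt q,2\sqrt q)$ of positive length. For $E\in I$, put
\[
\zeta=\frac{E-\ii\sqrt{4q-E^2}}{2q},\qquad g=\frac{\zeta}{1-\zeta^2},\qquad
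\Sigma_E=\begin{pmatrix}1&\frac{E}{q+1}\\ \frac{E}{q+1}&1\end{pmatrix}.
\]
Thus $q\zeta^2-E\zeta+1=0$ and $|\zeta|^2=1/q$. The function $\zeta$ extends holomorphically to the upper half-plane, with $\Im\zeta<0$. On the $(q+1)$-regular tree, the kernel of $(E+\ii0-A_{\mathbb T_q})^{-1}$ is $g\zeta^{\dist(x,y)}$. Its restriction to an edge is
\[
\fg=g\begin{pmatrix}1&\zeta\\ \zeta&1\end{pmatrix},\qquad\text{with}\quad -\Im\fg=\pi\varrho(E)\Sigma_E ,
\]
where $\varrho$ is the Kesten--McKay density.

The ensemble $\mathrm{COE}(n)$ is the unique law on symmetric unitary matrices which is invariant under $\Theta\mapsto u\Theta u^T$ for all $u\in U(n)$. Its eigenangles, multiplied by $n/2\pi$, converge to the point process $\Sine$ of intensity one, which is also the bulk limit of the GOE. This process is Pfaffian, with a kernel that vanishes at infinity \cite{Me}, so it is ergodic under translations. A random real symmetric matrix $H$ is called \emph{Cauchy} if $(H+\ii)(H-\ii)^{-1}$ follows the COE.

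\subsection{Presentation of our results}
Our only assumption concerns the graphs $G_N$ and the number $m=m_N$ of switchings.

\medskip
\textbf{(SW)} We have $m_N=o(N)$, and there are integers $r_N$ such that
\[
\frac{m_N\,r_N}{N\log\log N}\longrightarrow\infty\qquad\text{and}\qquad
\#\{x:\rho_{G_N}(x)<r_N\}\le \frac{N}{(\log N)^{9}} .
\]

In particular, \textbf{(SW)} holds whenever $N\log\log N/\mathrm{girth}(G_N)\ll m_N\ll N$. It implies that $G_N^{(m)}$ converges locally to the tree. Hence the number $N(I)$ of eigenvalues in $I$ satisfies $N(I)/N\to\int_I\varrho$.

We give three theorems, of which the last implies the other two. The first concerns the spectrum of one typical graph, seen at the scale of the level spacing.

\begin{thm}\label{thm:values}
Assume \emph{\textbf{(SW)}}, and let $\xi_E=\sum_j\delta_{N\varrho(E)(E_j-E)}$. For every bounded, vaguely continuous function $\Phi$ of a point configuration,
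\[
\frac1{|I|}\int_I\Phi(\xi_E)\,\dd E\longrightarrow\EE\,\Phi(\Sine)\qquad\text{in probability.}
\]
The empirical distribution of the spacings $N\varrho(E_j)(E_{j+1}-E_j)$, $E_j\in I$, converges in probability to the GOE spacing law.
\end{thm}

For an oriented edge $e=(x,y)$ of $G_N^{(m)}$, put
\[
u_j(e)=\sqrt N\,\Sigma_{E_j}^{-1/2}\big(\psi_j(x),\psi_j(y)\big)^T\in\R^2 .
\]
Distances between probability measures are taken in the L\'evy--Prokhorov metric.

\begin{thm}\label{thm:vectors}
Assume \emph{\textbf{(SW)}} and fix $\ell\ge1$. Given the graph, let $\nu_j$ be the law of $(u_j(e),\dots,u_{j+\ell-1}(e))$ for a uniform oriented edge $e$. Then
\[
\frac1{N(I)}\sum_{E_j\in I}\dist\big(\nu_j,\mathcal N(0,\mathrm{Id}_{2\ell})\big)\longrightarrow0\qquad\text{in probability.}
\]
\end{thm}

Our main theorem describes the Green's function at a real energy.

\begin{thm}\label{thm:main}
Assume \emph{\textbf{(SW)}} and fix $K\ge1$. Choose $E$ uniformly in $I$, and $K$ independent uniform oriented edges of $G_N^{(m)}$. Let $R$ be the $2K\times2K$ matrix of the entries of $(E-A)^{-1}$ at their endpoints, and let $\fg$ act on each edge. Then
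\begin{equation}\label{e:hat}
\widehat R=(-\Im\fg)^{-1/2}\,(R-\Re\fg)\,(-\Im\fg)^{-1/2}
\end{equation}
converges in law to a Cauchy matrix independent of $E$.
\end{thm}

\subsection{Consequences}
Consider the equilateral quantum graph built on $G_N^{(m)}$, with a symmetric edge potential and Kirchhoff conditions with a coupling constant, as in \cite{ISW}. Let $J$ be a compact interval in the interior of a band of absolutely continuous spectrum of the quantum tree $\mathbf T_q$. By \cite[Lemma 3.1 and Remark 4.4]{ISW}, there is an analytic injection $w:J\to(-2\sqrt q,2\sqrt q)$ which maps the eigenvalues in $J$ to those of $A$ in $w(J)$, with multiplicities. Theorem~\ref{thm:values} therefore holds for the quantum graph, with $|w'(\lambda)|\varrho(w(\lambda))$ in place of $\varrho(E)$.

On each edge, an eigenfunction is a linear function of its two vertex values. Combining Theorem~\ref{thm:vectors} with \cite[Lemma 4.2 and Appendix A.2]{ISW} gives the following. For most real normalized eigenfunctions $\phi$, with eigenvalue $\lambda\in J$, the restriction of $\sqrt N\phi$ to a random oriented edge is close in law to the centred Gaussian process with covariance
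\[
\frac1{\kappa_\lambda}\,\frac{\Im G^{\lambda+\ii0}_{\mathbf T_q}(t,t')}{\Im G^{\lambda+\ii0}_{\mathbf T_q}(o,o)} ,
\]
in the notation of that paper. The limiting density $\Psi_\lambda(t)$ found there is thus the variance of a Gaussian amplitude.

Quantum ergodicity follows as well, without expansion, and for bounded observables which may depend on the switched graph. Indeed, the $u_j$ have exactly the Gaussian second moments, so by Theorem~\ref{thm:vectors} we may truncate the entries of $u_ju_j^T-\mathrm{Id}$ with a small $L^1$ error. For $\ell$ consecutive indices, the truncated and recentred functions are almost orthogonal. Bessel's inequality then bounds the quantum variance by $C/\ell+o(1)$, for every $\ell$.

\begin{rem}
A switching has rank two. If the conclusion of Theorem~\ref{thm:values} holds for every $I$, then all but $o(N)$ eigenvalues of $G_N$ must have multiplicity at most $4m$. The graphs of \cite{LPS} therefore need at least $cN^{1/3}$ switchings. The best general bound on multiplicities known to us is $O(N/\mathrm{girth})$, and \textbf{(SW)} matches it up to the factor $\log\log N$.
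\end{rem}

\section{Relationship between the closed and open problems}\label{sec:open}

From now on, $c,C>0$ denote constants depending only on $q$ and $I$, unless stated otherwise. We ignore the finitely many energies at which a matrix inverted below is singular.

\subsection{Scattering matrices}
An \emph{open graph} $X$ is a $(q+1)$-regular graph in which some edges have been cut. The $n$ loose half-edges are its \emph{ports}. Let $v_\sigma$ be the vertex carrying the port $\sigma$, and let $W:\C^n\to\C^N$ send $\delta_\sigma$ to $\delta_{v_\sigma}$. Put
\[
\cG=(E-A_X-\zeta WW^T)^{-1},\qquad S=(1-\zeta^2)W^T\cG W-\zeta,\qquad U=1+(\zeta-\bar\zeta)W^T\cG W .
\]
The matrix $\cG$ is the restriction to $X$ of the Green's function of the regular graph obtained by grafting an infinite tree onto each port. We have
\begin{equation}\label{e:ward}
\cG-\cG^*=(\zeta-\bar\zeta)\,\cG^*WW^T\cG .
\end{equation}
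It follows that the symmetric matrix $U$ is unitary. Moreover
\[
S=\beta U-\alpha,\qquad\text{where}\quad\beta=\frac{1-\zeta^2}{\zeta-\bar\zeta},\quad\alpha=\frac{1-|\zeta|^2}{\zeta-\bar\zeta}\in\ii\R,\quad|\beta|^2-|\alpha|^2=1 .
\]
In particular $\|S\|\le C$. We call $S$ the scattering matrix, although it is not unitary.

A \emph{solution} is a pair $(\psi,\psi')\in\C^N\times\C^n$ with $(E-A_X)\psi=W\psi'$. One thinks of $\psi'$ as the values just beyond the ports. The \emph{amplitude} of a solution is $x=\psi'-\zeta W^T\psi$, which is the non-backtracking combination used in \cite[\S3.1]{ISW}. Then $\psi=\cG Wx$, and
\begin{equation}\label{e:amplitudes}
Sx=W^T\psi-\zeta\psi',\qquad Ux=\psi'-\bar\zeta W^T\psi,\qquad\beta^{-1}(1-\bar\alpha S)x=W^T\psi-\bar\zeta\psi' .
\end{equation}

Let $\iota$ be the real-linear reflection of $\C$ defined by $\iota(t'-\zeta t)=t-\zeta t'$ for $t,t'\in\R$. Explicitly, $\iota x=\beta\bar x-\alpha x$. We let it act on vectors coordinatewise. The amplitudes of real solutions lie in
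\[
\cV=\{x\in\C^n:Ux=\bar x\}=\{x\in\C^n:Sx=\iota x\}.
\]
For the real scalar product, $\C^n=\cV\oplus\ii\cV$ is an orthogonal sum, and the projection onto $\cV$ is $Px=\frac12(x+\overline{Ux})$. An orthonormal basis of $\cV$ is a unitary basis of $\C^n$.

\subsection{Gluing ports}
We identify a perfect matching $M$ of a set of ports with its permutation matrix. Gluing these ports along $M$ imposes $\psi'=MW^T\psi$ on them. This is equivalent to $x=MSx$ on these ports, because
\begin{equation}\label{e:mismatch}
x-MSx=(1+\zeta M)(\psi'-MW^T\psi).
\end{equation}
If a set $\mathsf b$ of ports is glued and its complement $\mathsf o$ stays open, eliminating $x_{\mathsf b}$ gives the new scattering matrix
\begin{equation}\label{e:glue}
S'=S_{\mathsf{oo}}+S_{\mathsf{ob}}(M-S_{\mathsf{bb}})^{-1}S_{\mathsf{bo}} .
\end{equation}

The next lemma relates all the ways of closing $X$ to the single matrix
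\begin{equation}\label{e:theta}
\Theta=\beta S(1-\bar\alpha S)^{-1}.
\end{equation}

\begin{lem}\label{lem:theta}
Let $M$ be a perfect matching of all the ports. Put $R=W^T(E-A_X-WMW^T)^{-1}W$, and define $\widehat R$ by \eqref{e:hat}, with $\fg$ acting on the pairs of $M$. Then
\[
\Theta=\Omega_M(\widehat R+\ii)(\widehat R-\ii)^{-1}\Omega_M ,
\]
where $\Omega_M=(1-\zeta M)|1-\zeta M|^{-1}$ is symmetric and unitary.
\end{lem}
\begin{proof}
We have $\fg=\zeta(1-\zeta M)^{-1}$ and $-\Im\fg=|\Im\zeta|\,|1-\zeta M|^{-2}$. For a solution, put $y=\psi'-MW^T\psi$, so that $W^T\psi=Ry$. By \eqref{e:amplitudes}, $\Theta$ sends
\[
W^T\psi-\bar\zeta\psi'=(1-\bar\zeta M)(R-\bar\fg)y\qquad\text{to}\qquad W^T\psi-\zeta\psi'=(1-\zeta M)(R-\fg)y .
\]
Since $y$ is arbitrary and $R-\fg=(-\Im\fg)^{1/2}(\widehat R+\ii)(-\Im\fg)^{1/2}$, the formula follows.
\end{proof}

\subsection{Averaging over the energy}
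Let $\cR=(E-H)^{-1}$, where $H$ is any real symmetric matrix. Boole's inequality (see \cite{AW}) and polarization give
\begin{equation}\label{e:boole}
\big|\{E:|\langle f,\cR f'\rangle|>t\}\big|\le C\|f\|\,\|f'\|/t .
\end{equation}
By the Birman--Schwinger principle, the number of eigenvalues of $W^T\cR W$ above $t>0$ equals the number of eigenvalues of $H+t^{-1}WW^T$ above $E$, minus that of $H$. Its integral over $E\in\R$ is $t^{-1}\tr WW^T=n/t$. The same holds below $-t$. For $\Lambda>0$, we deduce that $\|W^T\cR W\|\le\Lambda n$ outside a set of measure $2/\Lambda$, and that the integral of $\|W^T\cR W\|_{\HS}^2$ outside this set is at most $4\Lambda n^2$. Hence, for $E$ uniform in $I$,
\begin{equation}\label{e:tight}
n^{-1}\|W^T\cR W\|_{\HS}\quad\text{is bounded in probability, uniformly in $H$ and $W$.}
\end{equation}

\section{Proof of the main theorem}\label{sec:main}

We call the edges $e_1,\dots,e_{2m}$ \emph{sites}. A cut site has a port of type $1$ at its origin and a port of type $2$ at its terminus. Switching two sites means cutting them and gluing the ports of equal type. Let $X_j$ be the open graph in which the first $j$ pairs are switched and the other $2(m-j)$ sites are cut. Throughout, $E$ is uniform in $I$ and independent of the sites.

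When $k$ sites are open, we view $S$ as a $k\times k$ array of $2\times2$ blocks $S_{ab}$, with Hilbert--Schmidt norms $|S_{ab}|$. A $2\times2$ matrix $B$ acts on each site. We set
\begin{gather*}
d=\frac1k\sum_a|S_{aa}|^2,\qquad f=\frac1k\sum_{a,b}|S_{ab}|^4,\\
u=\frac1k\sum_B\sum_a|(SBS)_{aa}|^2,\qquad u_*=\frac1k\sum_B\sum_a\Big|(S^*BS)_{aa}-\tfrac12\tr B\Big|^2 ,
\end{gather*}
where $B$ runs over the four matrix units. The quantity $d$ measures the distance between $\cG$ and its value on the tree. We show in \S\ref{sec:start} that all four quantities are small for $X_0$. Gluing does not contract $d$, but it does contract $f$ and $u$, and this prevents $d$ from growing (\S\ref{sec:chain}).

\subsection{The fully open graph}\label{sec:start}

\begin{lem}\label{lem:start}
For $X_0$, we have $\EE d=o((\log N)^{-8})$ and $\EE(f+u+u_*)=o(1)$.
\end{lem}
\begin{proof}
Put $r=r_N-3$, and note that $r\le C\log N$. Fix a site $a$. Any other edge is a site with probability $p\sim4m/((q+1)N)$. By \textbf{(SW)}, we have $p\to0$ and $(1-p)^r=o((\log N)^{-9})$. We may assume that $\rho_{G_N}\ge r_N$ at both ends of $a$, since the other sites contribute $O((\log N)^{-9})$.

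Let $\sigma$ be a port of $a$ and $v=v_\sigma$. Define $\chi(y)=g\zeta^{j}$ if $y$ is at distance $j\le r$ from $v$ in $X_0$, and $\chi(y)=0$ otherwise. The equation for $\zeta$ gives
\[
(E-A_{X_0}-\zeta WW^T)\chi=\delta_v+g\zeta^{r+1}\varphi_1-g\zeta^r\varphi_2 .
\]
Here $\varphi_2$ is the indicator of the sphere of radius $r+1$ in $X_0$, and $\varphi_1$ counts the children of each vertex at distance $r$. These vectors do not depend on $E$, and $\EE\|\varphi_i\|^2\le Cq^r(1-p)^r$. By \eqref{e:ward} and the spectral theorem on the grafted graph,
\[
\int_I\|W^T\cG\varphi_i\|^2\,\dd E\le C\int_I|\Im\langle\varphi_i,\cG\varphi_i\rangle|\,\dd E\le C\|\varphi_i\|^2 .
\]
So the column $S\delta_\sigma$ differs from $\mathfrak s_\sigma=(1-\zeta^2)W^T\chi-\zeta\delta_\sigma$ by a vector of mean squared norm at most $C(1-p)^r$.

The vector $\mathfrak s_\sigma$ vanishes on $a$, which proves the bound on $d$. At a port $\tau\ne\sigma$ with $l=1+\dist_{X_0}(v,v_\tau)\le r+1$, it equals $\zeta^{l}$, and it vanishes elsewhere. Thus $|\mathfrak s_\sigma(\tau)|^2=q^{-l}$ is the probability that a non-backtracking walk entering through $\sigma$ leaves through $\tau$. Also $\mathfrak s_\sigma(\tau)^2=q^{-l}\omega^l$, where $\omega=q\zeta^2$ has modulus one and $|1-\omega|\ge c$.

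Two such walks, independent given the sites, separate before leaving with probability $1-O(p)$. After that they use disjoint sets of at most $r+1$ edges. Up to an error $o(1)$ in total variation, their exit times are therefore independent and geometric with parameter $p$, and their exit types are independent and uniform. For such a time $l$, we have $\EE\omega^l=O(p)$. Computing second moments, we obtain for $i=1,2$ the $L^2$ limits
\[
\sum_\tau|\mathfrak s_\sigma(\tau)|^4\to0,\qquad\sum_{\tau\text{ of type }i}\mathfrak s_\sigma(\tau)^2\to0,\qquad\sum_{\tau\text{ of type }i}|\mathfrak s_\sigma(\tau)|^2\to\frac12 .
\]
Since the ball around $a$ is a tree, for each site $b$ at most one of the four numbers $\mathfrak s_\sigma(\tau)$, $\sigma\in a$, $\tau\in b$, is non-zero. As $S$ is symmetric, the three limits give the claims on $f$, $u$ and $u_*$.
\end{proof}

\subsection{Closing the sites}\label{sec:chain}
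Given $E$, the set of sites and the pairs already glued, the next pair $(a,b)$ is uniform among the $k$ open sites. Primes denote values after this step.

\begin{lem}\label{lem:step}
Let $k\ge4$ and $\epsilon=\sqrt d+k^{-1/2}$. Averaging over $(a,b)$, we have
\begin{align}
(k-2)(\EE d'-d)&\le Cd\big(\sqrt u+f+\sqrt d\big)+Ck^{-1/2},\label{e:d}\\
(k-2)(\EE f'-f)&\le-2f+C(f^2+\epsilon),\label{e:f}\\
(k-2)(\EE u'-u)&\le-4u+C(u^{3/2}+f+\epsilon).\label{e:u}
\end{align}
\end{lem}
\begin{proof}
We use three elementary facts. First, $\sum_e|S_{ce}|^2\le C$ for each site $c$. Second, adding to $S$ a matrix of bounded rank and norm $\eta\le C$ changes $kd$, $kf$ and $ku$ by $O(\eta)$. This holds because the diagonal of such a matrix has $\ell^1$ norm $O(\eta)$, and because the matrix $(|S_{ce}|^3)$ is bounded by Schur's test. Third, taking $a$ and $b$ independent changes the mean of a bounded quantity by $O(1/k)$.

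Put $\theta=|S_{ab}|+|S_{aa}||S_{bb}|$, so that $\EE\theta^2\le C(d^2+1/k)$. If $\theta$ is below a small constant, direct multiplication shows that the inverse in \eqref{e:glue} is
\[
\begin{pmatrix}-S_{aa}&1-S_{ab}\\1-S_{ba}&-S_{bb}\end{pmatrix}^{-1}=\begin{pmatrix}S_{bb}&1\\1&S_{aa}\end{pmatrix}+O(\theta).
\]
On the remaining sites, write $S'=S+\Delta^1+\Delta^2+\Delta^3$, where
\[
\Delta^1_{ce}=S_{ca}S_{be}+S_{cb}S_{ae},\qquad\Delta^2_{ce}=S_{ca}S_{bb}S_{ae}+S_{cb}S_{aa}S_{be}.
\]
For small $\theta$, we have $|\Delta^3_{cc}|\le C\theta(|S_{ca}|^2+|S_{cb}|^2)$. In all cases $\Delta^3$ has bounded rank and norm $O(\theta)$, because $\|S'\|\le C$. For independent $a,b$, the matrix $\EE\Delta^1$ has bounded rank and norm $O(1/k)$.

\emph{Proof of \eqref{e:d}.} Deleting $a$ and $b$ lowers $kd$ by $2d$ on average. The remaining change is at most
\[
2\Re\sum_{c\ne a,b}\langle S_{cc},\Delta^1_{cc}+\Delta^2_{cc}\rangle+2\sum_c|\Delta^1_{cc}+\Delta^2_{cc}|^2+C\theta\sum_c|S_{cc}|\big(|S_{ca}|^2+|S_{cb}|^2\big)+C\theta^2 .
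\]
The second term has mean $O(1/k+fd)$. The third has mean $O(k^{-1/2}+d^{3/2})$, since $\sum_{a,c}|S_{aa}||S_{ca}|^2|S_{cc}|\le Ckd$ by Schur's test. In the first term we may include $c=a,b$, at the cost $O(\theta|S_{aa}|+\theta|S_{bb}|)$, whose mean is also $O(k^{-1/2}+d^{3/2})$. Then $\Delta^1$ contributes $O(1/k)$. Finally, $\EE\Delta^2=\frac2kSB_0S$, where $B_0=\frac1k\sum_bS_{bb}$ has norm at most $\sqrt d$. So $\Delta^2$ contributes $O(d\sqrt u)$.

For the other two bounds, put $\theta_1=|S_{ab}|+|S_{aa}|+|S_{bb}|$, whose mean is $O(\epsilon)$. The matrices $\Delta^2$ and $\Delta^3$, and the rows and columns $a,b$ of $\Delta^1$, have norm $O(\theta_1)$. We may thus keep or discard them at the cost $O(\epsilon)$.

\emph{Proof of \eqref{e:f}.} Deleting the rows and columns $a,b$ of $S$ lowers $kf$ by $4f-O(\epsilon)$ on average. Next,
\[
|S_{ce}+\Delta^1_{ce}|^4-|S_{ce}|^4\le4|S_{ce}|^2\Re\langle S_{ce},\Delta^1_{ce}\rangle+C|S_{ce}|^2|\Delta^1_{ce}|^2+C|\Delta^1_{ce}|^4 .
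\]
After summing over $c,e$ and averaging over independent $a,b$, the three terms are $O(1/k)$, $O(1/k)$ and $O(f^2)$. Hence $(k-2)\EE f'\le(k-4)f+C(f^2+\epsilon)$.

\emph{Proof of \eqref{e:u}.} Fix $B$ and put $Y=SBS$. Deleting the blocks $Y_{aa}$ and $Y_{bb}$, for all $B$, lowers $ku$ by $2u$ on average. For $c\ne a,b$, up to the discarded terms,
\[
Y'_{cc}-Y_{cc}=-S_{ca}BS_{ac}+S_{ca}Y_{bb}S_{ac}+\big(Y_{ca}S_{bc}+S_{ca}Y_{bc}+S_{ca}Y_{ba}S_{bc}\big)+(a\leftrightarrow b).
\]
For $c=a,b$, the right side is $O(\theta_1)$, so we may again include these sites. The sum over $c$ of its squared norm has mean $O(f+1/k)$. Its mean is
\[
-\frac2kY_{cc}+\frac2k(SB_1S)_{cc}+\eta_c,\qquad\text{where}\quad B_1=\frac1k\sum_bY_{bb},\quad\sum_c|\eta_c|\le Ck^{-1/2}.
\]
Since $|B_1|\le\sqrt u$, pairing with $2Y_{cc}$ and summing over $c$ and $B$ gives $-4u+O(u^{3/2}+\epsilon)$.
\end{proof}

\begin{prop}\label{prop:flat}
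For fixed $L\ge1$, the graph $X_{m-L}$ satisfies $\limsup_N\EE d\le CL^{-1/16}$.
\end{prop}
\begin{proof}
Index the steps by the number $k=2m,2m-2,\dots,2L$ of open sites. Put $h=u+C_1f$, with $C_1$ a large constant. By \eqref{e:f} and \eqref{e:u}, there is $c_0>0$ such that
\[
\EE h'\le(1-1/k)h+C\epsilon/k\qquad\text{whenever }h\le c_0 .
\]
Let $\delta_k=(\log N)^{-8}+k^{-1/4}$, which increases along the process. Stop as soon as $h>c_0$ or $d>\delta_k$. Let $y_k$ be the mean of $h$ at step $k$, restricted to the event that we have not stopped earlier. Then $y_{k-2}\le(1-1/k)y_k+C\sqrt{\delta_k}/k$, and so
\[
y_k\le(k/2m)^{1/3}y_{2m}+C\sqrt{\delta_k}.
\]
By \eqref{e:d}, the mean of the stopped process $h/c_0+d/\delta_k$ increases at step $k$ by at most $C(\sqrt{y_k}+\sqrt{\delta_k})/k$. Its initial mean is $o(1)$ by Lemma~\ref{lem:start}, and it exceeds $1$ if we stop. The probability of stopping is therefore at most
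\[
o(1)+C\sum_{k=2L}^{2m}\frac{(k/2m)^{1/6}\sqrt{y_{2m}}+\delta_k^{1/4}}{k}\le o(1)+\frac C{\log N}+CL^{-1/16}.
\]
If we do not stop, the final value of $d$ is at most $\delta_{2L}$. In any case $d\le C$.
\end{proof}

\subsection{Gaussian amplitudes}
The diagonal blocks of the projection $P$ are $P_{aa}=\Gamma+O(|S_{aa}|)$, where $\Gamma$ acts on each port by
\[
\Gamma x=\tfrac12\big(x+\overline{\alpha x/\beta}\big).
\]
As a real $2\times2$ matrix, $0<\Gamma<1$, and a direct computation gives
\begin{equation}\label{e:Gamma}
\langle x,\Gamma^{-1}x\rangle=2|\beta|^2\big(|x|^2-\Re(\alpha x^2/\beta)\big)=|x|^2+|\iota x|^2 .
\end{equation}
For $x=t'-\zeta t$, the right side is a multiple of $t^2-\frac{2E}{q+1}tt'+t'^2$. Hence $x$ has covariance proportional to $\Gamma$ exactly when $(t,t')$ has covariance proportional to $\Sigma_E$.

Given $x^1,\dots,x^\ell\in\cV$, each site $a$ carries a point $x_a\in(\C^2)^\ell$. Let $\mathscr N_E$ be the closed set of Gaussian laws on $(\C^2)^\ell$ with any mean and with covariance $\Sigma\otimes\mathrm{Id}_2\otimes\Gamma$, where $\Sigma\ge0$ is a real $\ell\times\ell$ matrix. The following is proved in Appendix~\ref{app}.

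\begin{prop}\label{prop:gauss}
Consider a deterministic sequence of energies in $I$ and of open graphs with an even number $k\to\infty$ of sites, such that $d+f+u+u_*\to0$. Let $M$ glue the sites along a uniform perfect matching. Fix $\ell$ and $\Lambda$. Then
\[
\sup\ \dist\Big(\frac1k\sum_a\delta_{x_a},\ \mathscr N_E\Big)\longrightarrow0\qquad\text{in probability,}
\]
where the supremum is over all $x^1,\dots,x^\ell\in\cV$ with $\|x^i\|^2\le\Lambda k$ and $\|x^i-M\iota x^i\|\le\Lambda$.
\end{prop}

\subsection{End of the proof}
Fix $K\ge2$, and let $\Theta$ be the matrix \eqref{e:theta} of $X_{m-K}$, which has size $4K$. Take any subsequential limit in law of $(E,\Theta)$. We show that in this limit $\Theta$ follows the COE, conditionally on $E$. Let $\mathsf H$ be the closed group of those $\mathsf u\in U(4K)$ for which $\Theta\mapsto\mathsf u\Theta\mathsf u^T$ preserves the conditional law. We write $M$ for the matching which produces $G_N^{(m)}$, and for its restrictions.

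\subsubsection*{Step 1. The group $\mathsf H$ contains $\Omega_MO(4K)\Omega_M^{-1}$}
Let $\cA$ be the set of ports of the last $K$ pairs, and $\cB$ that of the preceding $L$ pairs. We call an error \emph{small} if it tends to zero in probability as $N\to\infty$ and then $L\to\infty$.

In $X_{m-K-L}$, the open sites are exchangeable. The diagonal blocks of $S_{\cA\cA}$ are small by Proposition~\ref{prop:flat}, and the others have mean square $O(1/L)$. Hence $W_\cA^T\cG W_\cA-g$ is small. Now glue $\cA$, and let $\cG'$ be the Green's function of the graph in which only $\cB$ is open. Up to a small error,
\[
W_\cA^T\cG'W_\cA=(g^{-1}+\zeta-M)^{-1}=\fg .
\]
Put $\cR=(E-A)^{-1}$. The resolvent identity gives $\cG'=\cR+\cR W_\cB QW_\cB^T\cR$, where
\[
Q=(\zeta-M)+(\zeta-M)W_\cB^T\cG'W_\cB(\zeta-M)
\]
is bounded. Taking real parts, we find for $R=W_\cA^T\cR W_\cA$ that
\begin{equation}\label{e:quadratic}
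\widehat R=-\Xi\,(\Re Q)\,\Xi^T+\text{small},\qquad\Xi=(-\Im\fg)^{-1/2}W_\cA^T\cR W_\cB .
\end{equation}

For $\sigma\in\cB$, the pair $\psi=\cR\delta_{v_\sigma}$, $\psi'=MW^T\psi+\delta_\sigma$ is a real solution on $X_0$. Its amplitude $x^\sigma\in\cV$ satisfies $\|x^\sigma-M\iota x^\sigma\|\le2$, by \eqref{e:mismatch}. The site of $\sigma$ is uniform given the matching, so $\|x^\sigma\|^2/m$ is bounded in probability by \eqref{e:tight}. Apply \eqref{e:boole} with $f'=\delta_{v_\sigma}$ and $f=\sum_\tau\delta_{v_\tau}$, the sum being over the ports of one type. Since $\|f\|^2\le Cm$, the average of $x^\sigma_a$ over the sites tends to zero in probability. By Lemma~\ref{lem:start} and Proposition~\ref{prop:gauss}, the empirical law of $(x^\sigma_a)_{\sigma\in\cB}$ is then asymptotically a \emph{centred} element of $\mathscr N_E$.

Condition on $E$, the set of sites, the matching and $\cB$. This fixes $Q$ and the $x^\sigma$, while $\cA$ is a uniform sample of the remaining pairs. At a site $a$ of this sample, $x_a^\sigma$ records the values of $\cR\delta_{v_\sigma}$ at the ends of the two new edges. By the remark after \eqref{e:Gamma}, the $4K$ rows of $\Xi$ are asymptotically independent, centred and Gaussian, with a common covariance. Their joint law is invariant under $\Xi\mapsto O\Xi$ for $O\in O(4K)$. We conclude by \eqref{e:quadratic} and Lemma~\ref{lem:theta}, letting $L\to\infty$.

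\subsubsection*{Step 2. The group $\mathsf H$ contains $SU(4K)$}
Let $\mathfrak o$ be the Lie algebra of the group in Step 1. Traceless real symmetric matrices form an irreducible representation of $O(4K)$. So the Lie algebra of $\mathsf H$ either contains $\mathfrak{su}(4K)$, or is contained in $\mathfrak o\oplus\ii\R$. In the second case $\mathsf H$ normalizes $\mathfrak o$. It then preserves the line of symmetric matrices fixed by $\exp\mathfrak o$, which is spanned by
\[
\Omega_M^2=(1-\zeta M)(1-\bar\zeta M)^{-1}=c_1+c_2M,\qquad c_2\ne0 .
\]
However, $X_{m-K}$ does not depend on the order of the last $2K$ sites, so $\mathsf H$ contains all their permutations. Exchanging two sites of different pairs changes $M$, and hence moves this line. The second case is therefore impossible.

\subsubsection*{Step 3. The determinant of $\Theta$ is uniform}
The scattering matrix of $X_{m-K}$ extends holomorphically to a rectangle in the upper half-plane, based on a neighbourhood of $I$. It is uniformly bounded there, since $\|W^T\cG W\|\le|\Im\zeta|^{-1}$. As $m=o(N)$, the balls of any fixed radius around the last $2K$ sites are, with high probability, disjoint trees containing no other site. Hence $S(z)\to0$ in probability for each non-real $z$.

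A bounded sequence of holomorphic functions which tends to zero in the rectangle has boundary values tending weakly to zero. So in the limit, $\EE[F(S)\mid E]=0$ for every holomorphic polynomial $F$ in the entries with $F(0)=0$. The matrix $S=\beta U-\alpha$ is normal. Its spectrum lies on the circle $|s+\alpha|=|\beta|$, which encloses $0$ and not $1/\bar\alpha$. By \eqref{e:theta}, $\Theta$ is a uniform limit of polynomials in $S$ without constant term. Thus $\EE[(\det\Theta)^j\mid E]=0$ for all $j\ge1$.

\subsubsection*{Conclusion}
The group $SU(4K)$ acts transitively on the symmetric unitary matrices of a given determinant. By Steps 2 and 3, $\Theta$ follows the COE, independently of $E$.

Now apply Lemma~\ref{lem:theta} to the matching which \emph{restores} the last $2K$ edges, and so produces $G_N^{(m-K)}$. The corresponding $\widehat R$ converges to a Cauchy matrix. These edges are uniform among the unswitched ones. As $m=o(N)$, they are within $o(1)$, in total variation, of independent uniform oriented edges of $G_N^{(m-K)}$. Since $m+K$ also satisfies \textbf{(SW)}, Theorem~\ref{thm:main} holds for $2K$ edges, for every $K\ge2$. Finally, corners of Cauchy matrices are Cauchy \cite{Br}, which gives any number of edges. \qed

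\section{The case of eigenvalues and eigenvectors}\label{sec:eigen}

We now deduce Theorems~\ref{thm:values} and~\ref{thm:vectors}. A priori, some eigenvectors could be localized, and so invisible on a few random edges. This is ruled out by counting: the visible ones already have the full density of states.

\subsection{The limiting array}
Let $E$ be uniform in $I$, and put $x_j=N\varrho(E)(E-E_j)$. Relabel the eigenvalues by increasing $|x_j|$. We now normalize $u_j$ with $\Sigma_E$ instead of $\Sigma_{E_j}$, which changes it by a factor $1+o(1)$ when $x_j$ is bounded. The block of $\widehat R$ between two sampled edges $e,e'$ is
\[
\sum_j\frac{u_j(e)u_j(e')^T}{\pi x_j}.
\]
For a uniform edge, $\EE_e\,u_i(e)u_j(e)^T=\delta_{ij}\Sigma_E^{-1/2}\Sigma_{E_j}\Sigma_E^{-1/2}$. The terms with $|x_j|>T$ therefore have mean square at most $C\,\EE\sum_{|x_j|>T}x_j^{-2}\le C/T$. By the Kesten--McKay law, the mean number of the $x_j$ in a bounded interval tends to its length.

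Along a subsequence, the sequence $(1/x_j)_j$ and the law of $(u_j(e))_j$ given the graph and $E$ converge jointly in distribution. We denote the limits by $(1/x_j)_j$ and $\nu$. If there are only finitely many points, we complete them by $1/x_j=0$ and $u_j=0$. The process $\xi=\sum_j\delta_{x_j}$ has intensity at most one. Let $u_j^1$ be the first component of $u_j$. By Fatou's lemma,
\[
\mathsf U:\ell^2\to L^2(\nu),\qquad\mathsf Uc=\sum_jc_ju_j^1
\]
is a contraction. Let $u(1),u(2),\dots$ be conditionally independent with law $\nu$. By Theorem~\ref{thm:main}, the blocks
\begin{equation}\label{e:array}
\mathsf R_{ab}=\sum_j\frac{u_j(a)u_j(b)^T}{\pi x_j},\qquad a\ne b,
\end{equation}
have the law of the off-diagonal blocks of an infinite matrix whose corners are Cauchy.

A Cauchy matrix of size $n$ has Haar eigenvectors, independent of its eigenvalues $\cot(\theta_j/2)$, where the $\theta_j$ are COE eigenangles. Taking the same limit as $n\to\infty$ gives a second representation of the law of \eqref{e:array}. In it, $\xi$ is $\Sine$ and $\nu$ is standard Gaussian.

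\subsection{Identifying the limit}
We use the following theorem of Koltchinskii and Gin\'e \cite{KG}. For a symmetric square-integrable kernel $H$ and independent samples $\omega_a$, the spectrum of $n^{-1}(H(\omega_a,\omega_b)1_{a\ne b})_{a,b\le n}$ converges almost surely, in $\ell^2$, to that of the integral operator with kernel $H$.

Apply it to the top left entries in \eqref{e:array}. The operator is $\mathsf UD\mathsf U^*$, with $D=\operatorname{diag}(1/\pi x_j)$. By the second representation, its non-zero eigenvalues are $1/\pi y_j$, where $\sum_j\delta_{y_j}$ is distributed as $\Sine$. By the min-max principle,
\[
\#\{j:0<y_j<t\}\le\#\{j:0<x_j<t\}\qquad\text{for all }t>0,
\]
and likewise on the negative axis. The left side has mean $t$, and the right side has mean at most $t$. They are thus equal almost surely, and $\xi$ is $\Sine$. It follows that $\|\mathsf UD\mathsf U^*\|_{\HS}=\|D\|_{\HS}$ with $D$ injective, so $\mathsf U$ is an isometry.

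To identify $\nu$, condition on $\xi$, $\nu$ and the $u(b)$ with $b$ odd. Put $c(b)=Du^1(b)\in\ell^2$. The first column of $\mathsf R_{ab}$ is $\sum_jc_j(b)u_j(a)$. As $a$ runs over the even integers, these families, indexed by odd $b$, are independent with a common law. That law is the limit of their empirical laws, so it is a function of the array. By the second representation, it is almost surely centred Gaussian, with two independent and identically distributed components.

The $c(b)$ almost surely span a dense subspace of $\ell^2$, because a vector orthogonal to the support of their law lies in $\ker\mathsf UD=\{0\}$. Hence $\nu$ is centred Gaussian, with two independent and identically distributed components. As $\mathsf U$ is an isometry, $\nu$ is standard Gaussian.

\subsection{From averages to individual graphs}
The law of $\xi_E$ given the graph is a random probability measure. These measures are tight, since their means converge to $\Sine$. Shifting $E$ by $t/(N\varrho(E))$ shows that any limit is almost surely translation invariant. Since $\Sine$ is ergodic, it is extremal among invariant laws, so the limit equals $\Sine$ almost surely. This is the first part of Theorem~\ref{thm:values}. If $s_j$ are the rescaled spacings, then for each $t>0$,
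\[
\frac1N\sum_{E_j\in I}\min(s_j,t)=\int_I\varrho(E)\,1\{\xi_E((0,t))\ge1\}\,\dd E+o(1).
\]
Applying the first part on subintervals of $I$ gives the limit of the right side. These limits determine the spacing law, which proves the second part.

Finally, $\xi_E([0,1])$ converges in law, and its mean converges to that of the limit. It is therefore uniformly integrable. Since $\nu$ is standard Gaussian, the mean number of indices with $N\varrho(E)(E_j-E)\in[0,1]$ and $\dist(\nu_j,\mathcal N(0,\mathrm{Id}_{2\ell}))>\varepsilon$ tends to zero. Integrating over $E$ proves Theorem~\ref{thm:vectors}. \qed

\appendix
\section{An entropy argument}\label{app}

We prove Proposition~\ref{prop:gauss}. We add noise to an approximate solution, bound the entropy of the result from below by counting matchings, and bound it from above by the heat flow. The two bounds are compatible only in the Gaussian case. Here $n=2k$, constants may depend on $\ell$ and $\Lambda$, and $\mathsf h$ denotes differential entropy. We may assume that the energies converge.

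We need the main theorem of \cite{ACDGM}. Consider independent families of $k\times k$ matrices of bounded norm, all but one invariant in law under conjugation by permutations. Then the diagonal of an alternating product of their members, each stripped of its diagonal, tends to zero in the normalized Hilbert--Schmidt norm, in mean square. Apply this to the matching and to the four $k\times k$ components of $S$. Since $d\to0$, every non-empty alternating word $\mathsf w$ in $M$ and $S$ satisfies
\begin{equation}\label{e:words}
\frac1k\sum_a|\mathsf w_{aa}|^2\to0\qquad\text{in probability.}
\end{equation}

Suppose that the proposition fails. By tightness, along a subsequence there are sets $\mathcal M$ of matchings, of probability $\ee^{-o(k)}$, and admissible families $x=x(M)$, with the following properties. Uniformly on $\mathcal M$, the limits \eqref{e:words} hold, and the empirical law of the $x_a$ converges to some $\mu_0\notin\mathscr N_E$. This law has a finite second moment. It is $\iota$-invariant, because $\|x-M\iota x\|$ is bounded.

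Let $\gamma$ be the centred Gaussian law on $(\C^2)^\ell$ with independent coordinates of covariance $\Gamma$. Let $\mu_t$ be the law of $y+\sqrt t\,z$, for independent $y\sim\mu_0$ and $z\sim\gamma$. Finally, let $Z$ be standard Gaussian on $\cV^\ell$. At all but $o(k)$ sites, $Z_a$ has covariance $\Gamma+o(1)$.

\subsection{A noise which almost respects the matching}
Fix $\vartheta<1$ close to $1$, and put $s^2=1-\vartheta^2$ and $T=1-\vartheta MS$. Then
\[
T=(1+\vartheta\alpha M)(1-\kappa U_1),\qquad\kappa^2=\frac{\vartheta^2|\beta|^2}{1+\vartheta^2|\alpha|^2}<1,
\]
with $U_1$ unitary. Indeed, $\alpha$ is imaginary, so $1+\vartheta\alpha M$ is a multiple of a unitary matrix. With $V=T^{-1}(1+\vartheta\alpha M)$, we obtain
\[
\Pi:=s^2(T^*T)^{-1}=(1-\kappa^2)VV^*=V+V^*-1 .
\]
The factorization also shows that $(1-zMS)^{-1}$ is bounded, uniformly in $k$, on a complex neighbourhood of $[0,\vartheta]$. Expand it at $z=0$, and use \eqref{e:words} and Vitali's theorem. At all but $o(k)$ sites, the diagonal blocks of $T^{-1}$ and $MT^{-1}M$ are $1+o(1)$, and those of $T^{-1}M$ and $MT^{-1}$ are $o(1)$. In the same way, $\log|\det T|=o(k)$. At these sites,
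\begin{equation}\label{e:Pi}
\Pi_{aa}=1+o(1),\qquad(M\Pi)_{aa}=\vartheta(\alpha+\bar\alpha)+o(1)=o(1).
\end{equation}

Let $\chi$ be standard Gaussian on $\C^n=\R^{2n}$, and put $\eta=sT^{-1}\chi$, which has covariance $\Pi$. Let $Y\in\cV^\ell$ consist of $\ell$ independent copies of $P\eta$. It has three properties.

\emph{(a) At all but $o(k)$ sites, $Y_a$ has covariance $\Gamma+O(s)$.} We have $\vartheta S\eta=M(\eta-s\chi)$. By \eqref{e:Pi}, the pair $(\eta_a,(S\eta)_a)$ has covariance $1+O(s)$. So does $(\chi_a,(S\chi)_a)$, since $d+u_*\to0$. Now $(P\eta)_a$ and $(P\chi)_a$ are the same linear function of these pairs, and $P\chi$ is standard Gaussian on $\cV$.

\emph{(b) With high probability, the density of $Y$ on $\cV^\ell$, evaluated at $Y$, is at most $(2\pi\ee s^2)^{-k\ell}\ee^{o(k)}$.} Take an orthonormal basis of $\cV$ which diagonalizes $P\Pi P$. It is a unitary basis of $\C^n$, so Hadamard's inequality gives $\det_\cV(P\Pi P)\ge\det\Pi=s^{2n}\ee^{o(k)}$. The claim follows by the law of large numbers.

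\emph{(c) With high probability, $\|Y\|^2\le Ck$ and $\|Y-M\iota Y\|^2\le n\ell s^2(1+Cs)$.} The first bound follows from \eqref{e:Pi} and Gaussian concentration. For the second, let $\mathcal W=\{y:M\iota y=-y\}$. This space has real dimension $n$, and it is orthogonal to $\ii\mathcal W$ because $\det\iota=-1$. The matrix $1-MS$ maps $\cV$ into $\mathcal W$ and $\ii\cV$ into $\ii\mathcal W$. So $(1-MS)P\eta$ is the projection onto $\mathcal W$ of $(1-MS)\eta=s\chi+O(s^2\|\eta\|)$.

\smallskip
Put $X=x+Y$. Shrinking $\mathcal M$ and passing to a subsequence, we may assume that the empirical law of the pairs $(x_a,\operatorname{Cov}Y_a)$ converges. Since $\Pi$ is bounded, Gaussian concentration shows that the empirical law of the $X_a$ converges in probability to some $\mu^\vartheta$. By (a), the density of $\mu^\vartheta$ converges uniformly to that of $\mu_1$ as $\vartheta\to1$, and the second moments stay bounded. Hence $\mathsf h(\mu^\vartheta)\to\mathsf h(\mu_1)$.

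From now on, we condition $(M,X)$ on $M\in\mathcal M$, on the events in (b) and (c), and on this empirical law being within $o(1)$ of $\mu^\vartheta$. This event has probability $\ee^{-o(k)}$.

\subsection{The lower bound}
By (b) and (c), the density of $X$ at any point is at most $(2\pi\ee s^2)^{-k\ell}\ee^{o(k)}$ times the probability that a fresh uniform matching $M'$ satisfies
\begin{equation}\label{e:close}
\|X-M'\iota X\|^2\le n\ell s^2(1+Cs).
\end{equation}
By \eqref{e:Gamma}, the left side is the sum of $\langle w,\Gamma^{-1}w\rangle$ over the pairs $\{a,b\}$ of $M'$, where $w=X_a-\iota X_b$. Let $\mathcal K$ be the compact set of couplings $(y,y')$ of $\mu^\vartheta$ with itself for which $w=y-\iota y'$ satisfies $\EE\langle w,\Gamma^{-1}w\rangle\le4\ell s^2(1+Cs)$.

Take a finite partition of $(\C^2)^\ell$ into $\mu^\vartheta$-continuity sets. By Stirling's formula, a uniform matching induces a prescribed empirical law on pairs of cells with probability $\exp(-\frac k2\mathsf I+O(\log k))$, where $\mathsf I$ is the mutual information of that law. There are polynomially many such laws. Under \eqref{e:close}, their limit points come from $\mathcal K$. Refining the partition and using the compactness of $\mathcal K$, we see that \eqref{e:close} has probability at most $\exp(-\frac k2\inf_{\mathcal K}\mathsf I+o(k))$.

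On $\mathcal K$, the Gaussian maximum entropy bound gives
\[
\mathsf I\ge\mathsf h(\mu^\vartheta)-\mathsf h(w)\ge\mathsf h(\mu^\vartheta)-\mathsf h(\gamma)-2\ell\log s^2-Cs .
\]
The terms $\log s^2$ cancel, and we obtain
\begin{equation}\label{e:lower}
\liminf_{\vartheta\to1}\ \liminf_{k\to\infty}\ \frac{\mathsf h(X)}k\ \ge\ \ell\log(2\pi\ee)+\frac12\big(\mathsf h(\mu_1)-\mathsf h(\gamma)\big).
\end{equation}
Below, $\underline{\lim}$ denotes this iterated lower limit, with $\vartheta$ running along a sequence.

\subsection{The upper bound}
For $t>1$, put $X_t=X+\sqrt{t-1}\,Z$, with $Z$ independent of $X$. Let $\mathsf J_t$ be the Fisher information of $X_t$ on $\cV^\ell$. Let $v_t=\Gamma\nabla\log p_t$, where $p_t$ is the density of $\mu_t$. Since $\mu_t$ and the form \eqref{e:Gamma} are $\iota$-invariant, we have $v_t\circ\iota=\iota v_t$. So \eqref{e:Gamma} and de Bruijn's identity give
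\begin{equation}\label{e:debruijn}
\frac{\dd}{\dd t}\mathsf h(\mu_t)=\frac12\int\langle v_t,\Gamma^{-1}v_t\rangle\,\dd\mu_t=\int|v_t|^2\,\dd\mu_t .
\end{equation}

Let $F$ be a smooth, compactly supported vector field on $(\C^2)^\ell$, applied at each site. Testing the score of $X_t$ against $PF$ and integrating by parts, we get
\[
\mathsf J_t\ge-2\sum_a\EE\tr\big(P_{aa}\,DF(X_{t,a})\big)-\EE\|F(X_t)\|^2+\EE\|(1-P)F(X_t)\|^2 .
\]
We have $P_{aa}=\Gamma+o(1)$ at most sites, and the law of $X_{t,a}$ at a uniform site tends to $\mu_t$. Hence
\begin{equation}\label{e:fisher}
\mathsf D_t:=\underline{\lim}\,\frac{\mathsf J_t}k-\int|v_t|^2\dd\mu_t\ \ge\ \underline{\lim}\,\frac1k\EE\|(1-P)F(X_t)\|^2-\int|F-v_t|^2\,\dd\mu_t .
\end{equation}
Letting $F\to v_t$ in $L^2(\mu_t)$ shows that $\mathsf D_t\ge0$.

For $t_1>1$, we have $\mathsf h(X)\le\mathsf h(X_{t_1})-\frac12\int_1^{t_1}\mathsf J_t\,\dd t$, together with
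\[
\mathsf h(X_{t_1})\le k\ell\log\big(2\pi\ee(t_1+C)\big),\qquad\mathsf h(\mu_{t_1})\ge\mathsf h(\gamma)+2\ell\log t_1 .
\]
With \eqref{e:debruijn} and Fatou's lemma, these give
\[
\underline{\lim}\,\frac{\mathsf h(X)}k\le\ell\log(2\pi\ee)+\frac12\big(\mathsf h(\mu_1)-\mathsf h(\gamma)\big)-\frac12\int_1^{t_1}\mathsf D_t\,\dd t+\frac C{t_1}.
\]
Comparing with \eqref{e:lower} and letting $t_1\to\infty$, we find that $\mathsf D_t=0$ for almost every $t>1$. Fix such a $t$.

\subsection{The case of equality}
Given $X$, decompose $F(X_t)=F^0+F^1+F^2$ into Wiener chaoses in $Z$, of orders $0$, $1$ and at least $2$. The three parts remain orthogonal after applying $1-P$.

Discard the $o(k)$ sites at which the covariance of $Z_a$ is not $\Gamma+o(1)$. Since $F$ is bounded, this costs $o(k)$. For two distinct remaining sites, $|P_{ab}|\le C|S_{ab}|$. The canonical correlations of $Z_a$ and $Z_b$ are thus $O(|S_{ab}|)$, and the covariance of $F_a^2$ and $F_b^2$ is $O_F(|S_{ab}|^2)$. As $\sum_{a,b}|S_{ab}|^3\le Ck\sqrt f=o(k)$ and $\Gamma<1$, we get
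\[
\EE\|(1-P)F^2\|^2\ge c\sum_a\EE|F_a^2|^2-o(k).
\]
Insert this in \eqref{e:fisher}, and let $F\to v_t$. For $\mu_1$-almost every $y$, the function $z\mapsto v_t(y+\sqrt{t-1}\,z)$ then has no component of order at least $2$ in $L^2(\gamma)$. So $v_t$ is affine. Hence $\mu_t$ is Gaussian, and so is $\mu_0$, as one sees by dividing characteristic functions.

It remains to find the covariance. The linear part of $v_t$ is $\mathsf L=-\Gamma(\operatorname{Cov}\mu_t)^{-1}$. Using the first chaos in \eqref{e:fisher} shows that $\EE\|(1-P)\mathsf LZ\|^2=o(k)$ along a subsequence. The map $\mathsf L$ commutes with the reflection $\iota$. It is therefore an $\ell\times\ell$ array of maps $B+B'\iota$, where $B$ and $B'$ are real $2\times2$ matrices acting on the type of the port.

The operator $S-\iota$ is bounded and vanishes on $\cV$. For $z\in\cV$,
\[
(S-\iota)(B+B'\iota)z=(SB-BS+SB'S-B')z .
\]
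Since the $\ell$ components of $Z$ are independent, each entry of $\mathsf L$ satisfies
\[
\|SB-BS+SB'S-B'\|_{\HS}^2=o(k).
\]
As $d+u\to0$, most diagonal blocks of this matrix are $-B'+o(1)$, so $B'=0$. As $u_*\to0$,
\[
\frac1k\|SB-BS\|_{\HS}^2\longrightarrow2|B|^2-(\tr B)^2=2\big|B-\tfrac12\tr B\big|^2 ,
\]
so $B$ is scalar. The covariance of $\mu_t$, and hence that of $\mu_0$, thus has the form $\Sigma\otimes\mathrm{Id}_2\otimes\Gamma$. This contradicts $\mu_0\notin\mathscr N_E$, and proves Proposition~\ref{prop:gauss}. \qed

\end{document}
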